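\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[a4paper,textwidth=6.15in,textheight=9.05in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sR}{\mathsf R}
\newcommand{\cN}{\mathcal N}
\title[Formation of the Sadovskii dipole]{Formation and erosion of the Sadovskii dipole in the collision of vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the Sadovskii dipole forms spontaneously when two thin vortex rings collide head-on under the Euler equations. The initial cores may be nearly circular, and their distance may be any large fixed multiple of their size. In the limit of large ring radius, the cores pass through a family of steady planar pairs and come into contact at a finite slow time. They then keep the shape of a Sadovskii dipole and shed an explicit wake, while the radius and the maximal vorticity follow the $t^{4/3}$ law of Childress, Gilbert and Valiant. The result holds on every bounded interval of slow time, for a neighbourhood of initial data which includes smooth data. The main ingredient is a one-sided virial inequality at the touching dipole. No computer assistance is used.
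\end{abstract}
\maketitle

\section{Introduction}
Two coaxial vortex rings of opposite circulation which move towards each other expand, and their vorticity is amplified. For axisymmetric Euler flows without swirl, this collision is governed by
\begin{equation}\label{eq:euler}
 \partial_t\omega+\partial_r(u^r\omega)+\partial_z(u^z\omega)=0,\qquad
 \omega=\partial_ru^z-\partial_zu^r,\qquad \partial_r(ru^r)+\partial_z(ru^z)=0,
\end{equation}
with $\omega$ odd in $z$ and nonnegative for $z>0$. The quotient $\omega/r$ is transported. If it is initially bounded and has bounded support, there is a unique global solution \cite{Da}.

The computations of Shariff, Leonard and Ferziger \cite{SLF} show the two cores merging into a head, followed by a thin wake. The head resembles the touching planar dipole of Sadovskii \cite{Sa}, which Pierrehumbert \cite{Pi} found numerically at the end of a family of translating pairs. Childress, Gilbert and Valiant \cite{CGV} predicted that the head erodes and that the vorticity grows like $t^{4/3}$. Lim and Jeong \cite{LJ} proved that this rate cannot be exceeded. General lower bounds with smaller exponents were obtained in \cite{CJ,GMT,EY}.

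Sadovskii patches were constructed by Choi, Jeong and Sim \cite{CJS} and by Huang and Tong \cite{HT}; see \cite{ACJSW,QSW} for stability and geometric properties. Del Pino, Musso and Wei \cite{DMW} proved, with computer assistance, that the profiles in an explicit band are nondegenerate. Using this, del Pino, Juneman, Musso and Wei \cite{DJMW} constructed patch solutions of \eqref{eq:euler} which grow like $t^{4/3}$ for all time. Their rings are disjoint, but are prepared very close to the touching dipole. The amplitudes of possible oscillatory modes are selected by a degree argument.

This leaves two questions. Does the dipole \emph{form}, when the cores are initially far from touching? And is its erosion seen for data which have not been specially selected? We answer both affirmatively for thin rings. Our result covers any prescribed amplification factor. Unlike \cite{DJMW}, it does not describe a fixed solution as $t\to\infty$.

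The collision lasts for an unbounded number of turnover times, so continuous dependence on the data is of no use. Planar orbital stability does not apply either, since the planar impulse changes by an amount of order one. After contact, the head also loses most of its circulation. We deal with these difficulties by following a single scalar quantity, the excess of impulse. We do not follow the boundary of the evolving patch, and we need no information about oscillatory modes.

\subsection{Outline of the proof}

\paragraph{1. The steady states.}
Every steady pair of Morse index one, separated or touching, is nondegenerate. The proof counts the sign changes of the linearized velocity on the symmetry line. A separated pair can therefore be continued until it touches.

\paragraph{2. The excess of impulse.}
Energy and circulation single out one steady pair for each ring radius. Let $\delta$ be the amount by which the planar impulse of the solution exceeds that of this pair. Nondegeneracy shows that $\delta$ controls the square of the distance to the pair.

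\paragraph{3. A one-sided virial inequality.}
A direct estimate in slow time gives only $\delta'\le C\sqrt\delta$, which does not keep $\delta$ small. We construct a test function which removes the terms of size $\sqrt\delta$. At the touching dipole they cannot all be removed, because dilation does not preserve area. The remaining term has a sign, which is favourable when the rings expand.

\paragraph{4. The collision.}
We obtain $\delta'\le C\delta\log(1/\delta)$ up to vanishing errors. Osgood's lemma is applied once before contact and once after it.

\subsection{The steady pairs}
Let $\HH=\{X=(x,y):y>0\}$ and
\[
 G(X,X')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|X-X'|^2}\Big).
\]
We write $G\omega$ for the Green potential of $\omega$, and
\[
 M[\omega]=\int\omega,\qquad P[\omega]=\int y\omega,\qquad E[\omega]=\frac12\int\omega\,G\omega .
\]
A \emph{steady pair} is a nonempty bounded set $A\subset\HH$, Steiner symmetric about $x=0$, such that
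\[
 A=\{\Psi>0\},\qquad \Psi=\psi-Wy-k,\qquad\psi=G\one_A,\qquad W>0,\quad k\ge0 .
\]
The odd extension of $\one_A$ translates with speed $W$ under the planar Euler equations. We denote by $M,P,E$ the three functionals at $\one_A$, and put $\Gamma=\{\Psi=0\}\cap\HH$. Dilates of steady pairs are steady pairs.

The pair is \emph{separated} if $k>0$ and $\Gamma$ is a Jordan curve on which $\nabla\Psi\ne0$. It is a \emph{Sadovskii dipole} if $k=0$. In that case we show below that $A$ rests on a segment of the axis and that $\nabla\Psi\neq0$ on $\Gamma$. In both cases $\Gamma$ is smooth \cite{KNS}, and we put $\dd\sigma=\dd s/|\nabla\Psi|$ on it. The pair has \emph{index one} if
\[
 \mathcal B[\varphi]=\int_\HH|\nabla\varphi|^2-\int_\Gamma\varphi^2\dd\sigma
\]
is not negative definite on any two-dimensional subspace of $C_c^\infty(\HH)$.

\begin{proposition}[From discs to contact]\label{prop:branch}
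For all large $N$ there is a separated pair of index one whose boundary is a small perturbation of the unit circle centred at $(0,N)$.

Every separated pair of index one, with constants $W,k_1$, lies on a smooth curve of such pairs with the same $W$, parametrized by $k$ in an open interval containing $(0,k_1]$. On this curve $\frac{\mathrm d}{\mathrm dk}(E/M^2)>0$. As $k\downarrow0$, the pairs stay in a fixed ball and converge in $L^1$ to a Sadovskii dipole of index one.
\end{proposition}

The nearly circular pairs are those of Hmidi and Mateu \cite{HM}. Garc\'ia and Haziot \cite{GH} continued them globally; convergence to a touching pair is recorded as open in \cite{QZ}. We neither use nor claim an identification of our limit with the profiles of \cite{CJS,HT,DMW}.

\subsection{The limiting motion and the main theorem}
Fix a separated pair $A_1$ of index one, with area $M_1$ and energy $E_1$. When the ring radius is multiplied by $R$, so is the vorticity. Conservation of circulation and of kinetic energy then suggests a cross-section $A_R$ with
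\begin{equation}\label{eq:AR}
 M[\one_{A_R}]=M_1/R,\qquad E[\one_{A_R}]=E_1/R^3 .
\end{equation}
These conditions make $E/M^2$ proportional to $1/R$. By Proposition~\ref{prop:branch} they determine a dilate of one pair on the curve, for $R$ in an interval $(R_-,R_c)$ with $R_-<1<R_c<\infty$.

For $R>0$, let $S_R$ be the dilate of the limiting dipole with energy $E_1/R^3$. Then $A_R\to S_{R_c}$ as $R\uparrow R_c$. We set $A_R=S_R$ for $R\ge R_c$. Let $W(R)$ be the speed of $A_R$, and define
\begin{equation}\label{eq:ode}
 \sR'(\tau)=\sR\,W(\sR),\qquad \sR(0)=1 .
\end{equation}
Since $W$ is continuous and positive, $\sR$ reaches $R_c$ at a finite time $\tau_c$. Afterwards $W(R)=W(R_c)(R/R_c)^{-3/4}$, so that
\begin{equation}\label{eq:43}
 \sR(\tau)=R_c\Big(1+\tfrac34W(R_c)(\tau-\tau_c)\Big)^{4/3},\qquad\tau\ge\tau_c .
\end{equation}
The circulation of $R\one_{A_R}$ is $\gamma(R)=M_1\min\{1,(R_c/R)^{1/2}\}$. Integrals in $(r,z)$ are taken over $r,z>0$, with the measure $\dd r\dd z$.

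\begin{theorem}\label{thm:main}
Let $A_1$ be a separated pair of index one and let $T>0$. For a sequence $\eps\to0$, let $\omega^\eps$ be solutions of \eqref{eq:euler}, odd in $z$. Assume that $0\le\omega^\eps(0)\le\eps r$ for $z>0$, that $\omega^\eps(0)$ has bounded support in $\{\eps r\le1+o(1)\}$, and that
\begin{equation}\label{eq:data}
 \int(1+z)\,\big|\omega^\eps(0,r,z)-\one_{A_1}(r-\eps^{-1},z)\big|\longrightarrow0 .
\end{equation}
Then there are radii $a^\eps(t)$ for which the following hold uniformly in $\tau=\eps t\in[0,T]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Radius and vorticity: $\eps a^\eps(t)\to\sR(\tau)$ and $\|\omega^\eps(t)\|_{L^\infty}\to\sR(\tau)$.
\item Shape of the head:
\[
 \int z\,\big|\omega^\eps(t,r,z)-\sR(\tau)\one_{A_{\sR(\tau)}}(r-a^\eps(t),z)\big|\longrightarrow0 .
\]
If $T<\tau_c$, the weight $z$ can be replaced by $1+z$.
\item Wake: for every $\varphi\in C^1(\R)$,
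\[
 \int\varphi(\eps r)\,\omega^\eps(t)\longrightarrow
 \gamma(\sR(\tau))\varphi(\sR(\tau))-\int_1^{\sR(\tau)}\gamma'(s)\varphi(s)\dd s .
\]
\end{enumerate}
\end{theorem}

Thus for $\tau\ge\tau_c$ the head is a Sadovskii dipole obeying \eqref{eq:43}. It leaves behind the circulation $\frac12M_1R_c^{1/2}s^{-3/2}\dd s$ on $R_c<s<\sR(\tau)$. No rate is required in \eqref{eq:data}. The theorem therefore describes, to any given accuracy, all admissible data in a neighbourhood whose size is independent of the small parameter $\eps$. These data may be smooth, and may contain holes or filaments.

\section{Steady pairs and their contact geometry}\label{sec:geom}
\subsection{Elementary bounds and identities}
Since $G/y\le\pi^{-1}\min\{|X-X'|^{-1},\,y'|X-X'|^{-2}\}$, splitting the integral at distance $P[|w|]^{1/3}$ gives
\begin{equation}\label{eq:EP}
 |Gw|\le Cy\,P[|w|]^{1/3},\qquad E[w]\le CP[|w|]^{4/3}\qquad(|w|\le1).
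\end{equation}
For $w\in L^1\cap L^\infty$, the field $\nabla Gw$ is bounded and log-Lipschitz.

Put $\{F,\Theta\}=F_y\Theta_x-F_x\Theta_y$. If $w$ is bounded with bounded support and $\phi=Gw$, integration by parts gives
\begin{equation}\label{eq:rellich}
 \int w\{\phi,\Theta\}=\int\big[\Theta_{xy}(\phi_y^2-\phi_x^2)+(\Theta_{xx}-\Theta_{yy})\phi_x\phi_y\big]
 +\frac12\int_{y=0}\Theta_x\phi_y^2\dd x .
\end{equation}
For a steady pair, $\int_A\{\Psi,\Theta\}=0$. Let $U(x)=\psi_y(x,0)>0$, so that $\int_\R U=M$. The choices $\Theta=x$ and $\Theta=xy$ give the first two of the identities
\begin{equation}\label{eq:ident}
 WM=\int_A\psi_y=\frac12\int_\R U^2,\qquad
 V:=\int\psi_y^2=E+\frac12WP,\qquad 4E=3WP+2kM .
\end{equation}
The third follows by differentiating $E[\one_{sA}]=s^4E$. By the first,
\begin{equation}\label{eq:U0}
 \max U>2W .
\end{equation}

Let $\ell=\ell(\eta)$ be the half-width of $A$ at height $\eta$. As in \cite{DMW}, horizontal integration yields
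\begin{equation}\label{eq:psix}
 -\psi_x=\frac1{4\pi}\int\log\Big(1+\frac{16xy\ell\eta}{((x-\ell)^2+(y-\eta)^2)((x+\ell)^2+(y+\eta)^2)}\Big)\dd\eta .
\end{equation}
Hence $\psi_x<0$ and $U$ is strictly decreasing for $x>0$, with $U'<0$ wherever it exists.

\subsection{Monotonicity}
Put $\Phi=\psi/y$. It is continuous on $\overline\HH$ and equals $U$ on the axis. As in \cite{Bu}, we regard it as a function of $(x,\mathbf y)\in\R\times\R^3$, with $y=|\mathbf y|$. It is then the Newtonian potential of $\varrho=\one_A/|\mathbf y|$.

\begin{lemma}\label{lem:planes}
Let $A=\{\Psi>0\}$ be nonempty, bounded and even in $x$. If $k>0$, then $A$ is Steiner symmetric. If $k=0$, then $\Phi_y<0$ in $\HH$.
\end{lemma}
\begin{proof}
In $\R^4$ we have $A=\{\Phi>W+k/|\mathbf y|\}$. We move the planes $x=h$ if $k>0$, and $y_1=h$ if $k=0$. Call $h>0$ good if the reflection of the part of $A$ beyond the plane lies in $A$. Large $h$ are good.

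For good $h$, reflection does not decrease $\varrho$ at points beyond the plane. It increases $\varrho$ on a set of positive measure, since an even compactly supported density has no second parallel plane of symmetry. So reflection strictly increases $\Phi$, and the normal derivative of $\Phi$ on the plane is negative. The function $\Phi$ is $C^1$ near the intersection of the plane with $\overline A$, because this intersection avoids $\mathbf y=0$. By compactness, all nearby $h$ are good. A positive limit of good values is good, since the weak inequality for $\Phi$ persists. Thus every $h>0$ is good.
\end{proof}

\subsection{The contact points}
The following estimates are close to those of \cite{HT,DMW}. We need them for an arbitrary dipole.

\begin{lemma}\label{lem:contact}
A Sadovskii dipole has the form $A=\{0<y<f(x)\}$. Here $f$ is continuous and even, vanishes exactly for $|x|\ge l$, and is $C^1$ on $(-l,l)$ and decreasing on $(0,l)$. Put
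\[
 d(x)=\big|l-|x|\big|,\qquad\lambda(x)=\log(2+1/d(x)),\qquad\vartheta=-\Phi_y .
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item $c\le\vartheta\le C$ in $A$, and $y|y-f(x)|\,\vartheta\le C|\Psi|$ in $\HH$.
\item For small $\theta$, $|\Phi_x|\ge c\log(1/\theta)$ within distance $\theta$ of $(\pm l,0)$.
\item $cd\lambda\le f\le Cd\lambda$ and $|f'|\le C\lambda$ on $(-l,l)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The description of $A$ follows from Lemma~\ref{lem:planes} and \eqref{eq:psix}, with $U(l)=W$. We claim that $\vartheta$ is comparable to the bounded function
\[
 \vartheta_0(X)=y\int_A\frac{y'\dd X'}{(|x-x'|+y+y')^4}.
\]
Indeed, $-\partial_{y_1}\varrho$ is odd in $y_1$ and is at least $y_1|\mathbf y|^{-3}\one_A$ for $y_1>0$. The Green function of this half-space is at least $cy_1y_1'(|x-x'|+|\mathbf y|+|\mathbf y'|)^{-4}$. Hence $\vartheta\ge c\vartheta_0$.

In the other direction, $|\partial_y(G/y)|$ is at most $Cyy'(|x-x'|+y+y')^{-4}$ if $|X-X'|\ge y/2$, and at most $C/(y|X-X'|)$ otherwise. The second region contributes at most a constant, and only if $A$ meets $B(X,y/2)$. In that case the monotonicity of $f$ gives a square of side $cy$ in $A\cap B(X,Cy)$, so that $\vartheta_0\ge c$. This proves the claim and the first part of (a). For the second part use $|\Psi|\ge y|\int_f^y\vartheta|$, together with $\vartheta_0(x,\eta)\ge c\vartheta_0(x,y)$ for $y/2\le\eta\le y$.

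By (a), $f$ is comparable to $U-W$ on $(-l,l)$. Keeping a fixed interval of heights in \eqref{eq:psix} gives $U-W\ge cd$. Thus $f\ge cd$, that is, $l-\ell(\eta)\le C\eta$. Within distance $\theta$ of $(l,0)$, the integrand in \eqref{eq:psix} is therefore at least $cy/\eta$ for $\theta\le\eta\le c$. This proves (b), and hence $U-W\ge cd\lambda$. The log-Lipschitz bound gives $U-W\le Cd\lambda$ and $|\Phi_x|\le C\log(2+1/y)$. Since $f'=\Phi_x/\vartheta$, (c) follows.
\end{proof}

\section{The linearized operator and its kernel}\label{sec:lin}
Let $A$ be a separated pair or a Sadovskii dipole. On $L^2(\sigma)$ put
\[
 Kp=G(p\dd\sigma)|_\Gamma,\qquad Q(p,p')=\langle(1-K)p,p'\rangle,\qquad Q[p]=Q(p,p).
\]
A normal displacement $h$ of $\Gamma$ corresponds to $p=|\nabla\Psi|h$. The linearized boundary equation is $(1-K)p=-\dot Wy-\dot k$.

\subsection{Compactness}
We follow \cite{DMW}. We have $G\le\frac1{2\pi}\log\frac{y+y'}{|y-y'|}$, which is an integrable convolution kernel in the variable $\log y$. Consequently, if the projection of a measure $|\nu|$ on the $y$-axis is $m(y)\dd y$, then
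\begin{equation}\label{eq:schur}
 E[\nu]\le C\int y\,m(y)^2\dd y .
\end{equation}
Near contact, $\dd\sigma=\dd y/(y|\Phi_x|)$. By Lemma~\ref{lem:contact}(b), $E[p\dd\sigma]\le C\|p\|^2/\log(1/\theta)$ for $p$ supported within distance $\theta$ of the contact points. On compact subarcs the kernel is logarithmic.

So $p\mapsto G(p\dd\sigma)$ is compact from $L^2(\sigma)$ to $\dot H^1_0(\HH)$, and its adjoint is the trace on $\Gamma$. Thus $K$ is compact and self-adjoint, and $\mathcal B$ is bounded on $\dot H_0^1$. The forms $Q$ and $\mathcal B$ have the same index, and this map identifies their kernels.

\subsection{Translations and dilation}
The functions $\Psi_x$, $\Psi_y$ and $\zeta=-X\cdot\nabla\Psi$ belong to $L^2(\sigma)$, since $\Gamma$ has finite length. Let $\mathcal P$ denote the Poisson integral in $\HH$. Differentiating the potentials of the translates and dilates of $A$ gives
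\begin{equation}\label{eq:dil}
 G(\Psi_x\dd\sigma)=\psi_x,\qquad G(\Psi_y\dd\sigma)=\psi_y-\mathcal PU,\qquad G(\zeta\dd\sigma)=2\psi-X\cdot\nabla\psi .
\end{equation}
On $\Gamma$ these become
\begin{equation}\label{eq:fields}
 (1-K)\Psi_x=0,\qquad(1-K)\Psi_y=\mathcal P(U-W),\qquad(1-K)\zeta=-(Wy+2k).
\end{equation}
By the divergence theorem, $\int\zeta\dd\sigma=2M$ and $\int y\zeta\dd\sigma=3P$. In particular $Q[\zeta]<0$.

\subsection{The kernel}
The combination of nodal counting with symmetry identities used next goes back to Lin \cite{Lin}.

\begin{proposition}[Nondegeneracy]\label{prop:nondeg}
If $A$ has index one, then $\operatorname{Ker}(1-K)=\operatorname{span}\{\Psi_x\}$. Moreover, $Q[p]>0$ whenever $\int(Wy+2k)p\dd\sigma=0$ and $p\notin\operatorname{span}\{\Psi_x\}$.
\end{proposition}
\begin{proof}
On odd functions, $K$ has a positive kernel on $\Gamma\cap\{x>0\}$, and $-\Psi_x$ is a positive eigenfunction there. So $1$ is the largest odd eigenvalue, and it is simple; compare \cite{DMW}.

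Suppose that $p\ne0$ is even and $Kp=p$. Put
\[
 \varphi=G(p\dd\sigma),\qquad v(x)=\varphi_y(x,0),\qquad \dot P=\int yp\dd\sigma .
\]
Contact points are excluded whenever we evaluate $v$. Pairing \eqref{eq:fields} with $p$ gives
\begin{equation}\label{eq:two}
 \int_\R(U-W)v\dd x=0,\qquad W\dot P+2k\int_\R v\dd x=0 ,
\end{equation}
where the last term is absent if $k=0$. Fubini's theorem applies in that case because $\mathcal P|U-W|\le Cy^{1/2}$ on $\Gamma$ and $\dd\sigma\le C\dd y/y$ near contact.

\emph{Nodal domains.} An element of the kernel of $\mathcal B$ is continuous in $\HH$ and harmonic on the two sides of $\Gamma$. If it vanishes on an open set, then it vanishes on $\Gamma$, and so identically. In particular $v\not\equiv0$, by uniqueness for the Cauchy problem.

A nonzero element of the kernel has at most two nodal domains. Otherwise its restrictions to two of them would span a plane on which $\mathcal B=0$. A nonzero vector of this plane orthogonal to the negative eigenvector would lie in the kernel and vanish on the third domain.

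Apply this to $\varphi+s\psi_x$. By the Jordan curve theorem, for no $s\in\R$ does $v+sU'$ take strictly alternating signs at four ordered points of $\R$. Put $\xi=v/|U'|$ on $x>0$. The sign of $v+sU'$ is that of $\xi(x)-s$ at $x>0$, and that of $\xi(x)+s$ at $-x$.

\emph{Normalization.} At infinity, $v=\dot P/(\pi x^2)+O(x^{-4})$ and $U'\sim-2P/(\pi x^3)$. If $\dot P\neq0$, choose the sign of $p$ so that $\dot P>0$. Then $\xi\to+\infty$, and \eqref{eq:two} forces $k>0$ and $\int v<0$. If $\dot P=0$, then $\xi\to0$, and we choose the sign so that $\xi$ is negative somewhere. In both cases $\xi$ takes a negative value and has a nonnegative limit.

\emph{Monotonicity.} Suppose that $\xi(x_1)>s>\xi(x_2)$ with $0<x_1<x_2$. If $s<0$, the signs of $v+sU'$ alternate at $-x_2,x_1,x_2$ and a large $x_3$. This is impossible. It follows that $\xi<0$ near $0$. If $s>0$, the signs then alternate at $-x_1,x_0,x_1,x_2$ for small $x_0>0$, which is again impossible.

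Hence $\xi$ is nondecreasing and not constant. It is bounded near a contact point, so $v$ is integrable. If $\dot P=0$, then $\xi\le0$. In all cases $\int v\le0$.

\emph{The contradiction.} Put $U_0=U(0)$ and let $U(x_*)=U_0/2$. Since $\int_0^\infty(U_0/2-U)|U'|\dd x=0$, the first identity in \eqref{eq:two} reads
\[
 0=\int_0^\infty\Big(\frac{U_0}2-U\Big)\big(\xi-\xi(x_*)\big)|U'|\dd x+\Big(W-\frac{U_0}2\Big)\int_0^\infty v\dd x .
\]
The first term is positive, and the second is nonnegative by \eqref{eq:U0}. So the even kernel is trivial.

Finally, the constraint in the statement means $Q(p,\zeta)=0$. As $Q[\zeta]<0$ and the index is one, $Q$ is nonnegative on this hyperplane and vanishes there only on its kernel.
\end{proof}

\section{Nonlinear coercivity}\label{sec:coerc}
By a \emph{compact family} we mean either a smooth compact arc of separated pairs of index one, or a compact interval of dilates of one Sadovskii dipole of index one. Fix such a family, and an odd function $g\in C_c^\infty(\HH)$ such that $\int_Ag_x>0$ for all its members.

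We consider densities $0\le\omega\le1$ with bounded support and with $M[\omega]$ below a fixed constant. For $A$ in the family, put
\[
 w=\omega-\one_A,\qquad\phi=Gw,\qquad D=\int|\Psi||w|=-\int\Psi w .
\]
All constants are uniform over the family.

\begin{proposition}[Coercivity]\label{prop:coerc}
There is $D_0>0$ such that the following hold when $D\le D_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E[|w|]\le CD$ and $\int(y+k)|w|\le C\sqrt D$.
\item If, for some $\eta\ge0$,
\begin{equation}\label{eq:H}
 \Big|\int gw\Big|\le\eta,\qquad\int yw\le\eta,\qquad k\int w\le\eta,\qquad E[\omega]\ge E-\eta,
\end{equation}
then $D+|\int yw|+k|\int w|\le C\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
For small $\theta$, split $w$ into three pieces. The piece $w^c$ lies within distance $\theta$ of the contact points, if there are any. The piece $w^t$ lies in a thin tube around the rest of $\Gamma$. The remainder is $w^o$.

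On the support of $w^o$ we have $|\Psi|\ge c_\theta(y+k)$. By \eqref{eq:EP},
\begin{equation}\label{eq:wo}
 \int(y+k)|w^o|\le C_\theta D,\qquad E[|w^o|]\le C_\theta D^{4/3}.
\end{equation}
Let $m(y)=\int|w^c|\dd x$. Since $|w|\le1$, Lemma~\ref{lem:contact}(b) gives $\int|\Psi||w^c|\dd x\ge c\log(1/\theta)\,y\,m(y)^2$. By \eqref{eq:schur} and Cauchy--Schwarz,
\begin{equation}\label{eq:wc}
 E[|w^c|]\le\frac{CD}{\log(1/\theta)},\qquad\int y|w^c|\le C\theta\sqrt D .
\end{equation}
In the tube use normal coordinates $(s,n)$, in which $|\Psi|=|\nabla\Psi(s)||n|(1+O(n))$. On each normal segment $|w|\le1$, and $w$ has opposite signs on the two sides of $\Gamma$. Therefore
\begin{equation}\label{eq:bath}
 \int|n||w^t|\dd n\ge\max\Big\{\frac12\Big(\int w^t\dd n\Big)^2,\ \frac14\Big(\int|w^t|\dd n\Big)^2\Big\}.
\end{equation}
Thus $\int|w^t|\dd n$ has norm $O(\sqrt D)$ in $L^2(\mathrm ds)$. Since $G\le C\log(C/|s-s'|)$ in the tube, (a) follows.

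For (b), expand the energy:
\begin{equation}\label{eq:expand}
 E[\omega]-E=W\int yw+k\int w-D+E[w].
\end{equation}
Together with (a) and \eqref{eq:H}, this gives
\begin{equation}\label{eq:cons}
 D-E[w]\le C\eta,\qquad\Big|\int yw\Big|+k\Big|\int w\Big|\le C(D+\eta).
\end{equation}
If (b) fails for every $D_0$, there is a sequence with $D_j\to0$ and $\eta_j/D_j\to0$, along which the pairs converge within the family. By \eqref{eq:bath}, a subsequence of $w_j/\sqrt{D_j}$ converges in $\HH$, locally in the sense of measures, to $p\dd\sigma$ with $\|p\|^2\le2$.

The energies converge as well: $E[w_j]/D_j\to\frac12\langle Kp,p\rangle$. For the tube piece, the region $|s-s'|<\kappa$ contributes $O(\kappa\log(1/\kappa))$ by the $L^2$ bound, and $G$ is continuous elsewhere. The other pieces are removed by \eqref{eq:wo} and \eqref{eq:wc}, letting first $j\to\infty$ and then $\theta\to0$.

The same bounds allow us to pass to the limit in \eqref{eq:cons} and in the first condition of \eqref{eq:H}. We obtain
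\[
 \langle Kp,p\rangle\ge2\ge\|p\|^2,\qquad\int(Wy+2k)p\dd\sigma=0,\qquad\int gp\dd\sigma=0 .
\]
By Proposition~\ref{prop:nondeg}, $p$ is a nonzero multiple of $\Psi_x$. But $\int g\Psi_x\dd\sigma=-\int_Ag_x\neq0$, a contradiction.
\end{proof}

\section{The branch of steady pairs}\label{sec:branch}
We prove Proposition~\ref{prop:branch}. For even normal graphs in $C^{3,\alpha}$ over a smooth Jordan curve in $\HH$, the boundary equation $\Psi|_\Gamma=0$ depends smoothly on the graph. Any solution with $k>0$ is a separated pair, by the maximum principle, Hopf's lemma and Lemma~\ref{lem:planes}.

\subsection{Nearly circular pairs}
Prescribe the area $\pi$ and the centroid $(0,N)$. Shift the centroid to the origin and absorb a constant into $k$. The boundary equation is then smooth in $1/N$. At $1/N=0$ it is solved by the unit disc. There the operator $1-K$ multiplies the $n$th cosine mode by $1-1/n$, and the modes $n=0,1$ of the equation determine $k$ and $W$. As in \cite{HM}, the implicit function theorem gives pairs for all large $N$, with
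\[
 k=\tfrac12\log N+O(1),\qquad W=\frac1{4N}+O(N^{-2}),\qquad W'(N)<0 .
\]
By continuity, $Q$ is positive on even functions orthogonal to $1$ and $y$. The tangent $p$ to this family satisfies $\int p\dd\sigma=0$, $\int yp\dd\sigma=\pi$ and $(1-K)p=-W'y-k'$. It is $Q$-orthogonal to the preceding functions, and $Q[p]=-\pi W'>0$. Also $Q\ge0$ on odd functions. Hence $Q\ge0$ on functions of mean zero, and the index is one.

\subsection{Local continuation}
Fix $W$. By Proposition~\ref{prop:nondeg}, a separated pair of index one has a locally unique smooth continuation in $k$. No even eigenvalue of $K$ equals $1$, so the index is preserved.

The tangent $\dot p$ satisfies $(1-K)\dot p=-1$. Hence $Q[\dot p]=-\dot M$ and $Q(\dot p,\zeta)=-2M$. Put $p_0=\dot p-\dot M\zeta/(2M)$, which has mean zero. Then
\begin{equation}\label{eq:p0}
 M^2\frac{\mathrm d}{\mathrm dk}\frac E{M^2}=W\int yp_0\dd\sigma=-Q(\zeta,p_0)
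 =\frac{Q(\dot p,\zeta)^2-Q[\dot p]Q[\zeta]}{2M}>0 .
\end{equation}
The inequality holds because $\dot p$ and $\zeta$ are independent, so that $Q$ has signature $(1,1)$ on their span.

\subsection{Compactness}
Along the curve $\dot E=W\dot P+k\dot M$. By \eqref{eq:ident}, the action $\mathcal S=WP+kM-E$ therefore satisfies
\[
 \mathcal S=\tfrac14WP+\tfrac12kM,\qquad\dot{\mathcal S}=M>0 .
\]
So $P$ stays bounded as $k$ decreases. For $X\in A$ and $L>0$,
\[
 \pi W\le\int_{A\cap B(X,L)}\frac{\dd X'}{|X-X'|}+\frac P{L^2}.
\]
For a fixed large $L$ this gives $|A\cap B(X,L)|\ge c$. The ball thus carries impulse at least $c\max\{1,y-L\}$. This bounds $y$ on $A$. By Steiner symmetry it also bounds $|x|$.

Let $k_j\downarrow k_*\ge0$. Along a subsequence, $\Psi_j\to\Psi$ in $C^1$. Since $\Delta\Psi=0$ almost everywhere on $\{\Psi=0\}$, the weak limit of $\one_{A_j}$ is $\one_{\{\Psi>0\}}$. The convergence is therefore strong, and the limit is a steady pair.

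We claim that $\nabla\Psi\ne0$ on $\Gamma$. For $k_*=0$ this is Lemma~\ref{lem:planes}. For $k_*>0$ we use the instability of singular points, in the spirit of \cite{MW}. Suppose that $\Psi$ and $\nabla\Psi$ vanish at $X_0$. By the strong maximum principle, $X_0$ is a limit of points of $\Gamma_j$. These curves are connected, with diameter at least $c$. At distance $\rho$ from $X_0$ we have $|\nabla\Psi_j|\le o(1)+C\rho\log(1/\rho)$. For small $\rho_1<\rho_2$ it follows that
\[
 \liminf_j\sigma_j\{\rho_1<|X-X_0|<\rho_2\}\ge c\int_{\rho_1}^{\rho_2}\frac{\dd\rho}{\rho\log(1/\rho)} .
\]
The right side diverges as $\rho_1\to0$. A cutoff equal to one on this annulus and supported in $\rho_1/2<\rho<2\rho_2$ can be chosen with bounded Dirichlet integral. Two such cutoffs with disjoint supports contradict index one.

Consequently $\sigma_j\to\sigma$ locally in $\HH$, and the limit has index one. If $k_*>0$, it is a separated pair, and the boundaries converge smoothly by elliptic regularity \cite{KNS}. The curve then extends past $k_*$. So it exists for all $k\in(0,k_1]$.

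As $k\downarrow0$, every limit point is a Sadovskii dipole of index one. All have the same action, hence the same $P$ and $E$. Proposition~\ref{prop:coerc}(b) with $\eta=0$ shows that each limit point is isolated among them. The limit set is connected, so it is a single dipole. This proves Proposition~\ref{prop:branch}.\qed

\section{The virial inequality}\label{sec:virial}
We keep the notation of Section~\ref{sec:coerc}. Put $\mu(s)=s\log(2+1/s)$ and
\[
 \cN_\Theta[\omega]=\int\omega\{G\omega-Wy,\Theta\}.
\]
This is the rate of change of $\int\omega\Theta$ under the planar Euler flow, in the frame moving with speed $W$. Recall that $V=\int\psi_y^2$.

\begin{proposition}[One-sided virial inequality]\label{prop:virial}
To each member of a compact family one can associate a function $\Theta\in C^1(\overline\HH)$ as follows. The functions $\Theta$ and $\nabla\Theta$ are uniformly bounded, and $\nabla\Theta$ vanishes outside a fixed vertical strip. In the uniform norm, $\Theta$ is a Lipschitz function of the parameter. If $D\le D_0$, then
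\begin{equation}\label{eq:Thx}
 \int\omega\,\Theta_x=\frac VW+O(\sqrt D).
\end{equation}
If in addition \eqref{eq:H} holds, then
\begin{equation}\label{eq:virial}
 \cN_\Theta[\omega]\le2\int\psi_y\phi_y+C\mu(\eta).
\end{equation}
\end{proposition}

We take
\[
 \Theta=\frac12\Theta_1+\frac EW\Theta_2,\qquad\Theta_1=xy\chi,
\]
where $\chi\in C_c^\infty(\R^2)$ equals one near all members of the family. The function $\Theta_2$ will satisfy
\begin{equation}\label{eq:Th2}
 \int\omega\,\partial_x\Theta_2=1+O(\sqrt D),\qquad\cN_{\Theta_2}[\omega]\le C\mu(\eta).
\end{equation}
Since $\int\omega\,\partial_x\Theta_1=P+O(\sqrt D)$, formula \eqref{eq:Thx} will follow from \eqref{eq:ident}.

For any test function $\Xi$, the divergence theorem gives $\int_A\{\phi,\Xi\}=-\int\phi\{\Psi,\Xi\}\dd\sigma$. Hence
\begin{equation}\label{eq:N}
 \cN_\Xi[\omega]=\int w\Lambda_\Xi+\int w\{\phi,\Xi\},\qquad
 \Lambda_\Xi=\{\Psi,\Xi\}-G\big(\{\Psi,\Xi\}\dd\sigma\big).
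\end{equation}

\subsection{The stretching term}
By \eqref{eq:rellich} and Proposition~\ref{prop:coerc}(a), $\int w\{\phi,\Theta_1\}=O(D)$. Also
\begin{equation}\label{eq:cut}
 |\Lambda_{\Theta_1}-\Lambda_{xy}|=|\{\Psi,(1-\chi)xy\}|\le C|\Psi| ,
\end{equation}
since the bracket is $O(y)$ and vanishes near $\overline A$. Polarizing \eqref{eq:rellich} gives
\[
 \int w\Lambda_{xy}=2\int(\psi_y\phi_y-\psi_x\phi_x)-W\int yw
 =4\int\psi_y\phi_y-2\int\psi w-W\int yw .
\]
Here $\int\psi w=W\int yw+k\int w-D$. By Proposition~\ref{prop:coerc}(b),
\[
 \tfrac12\cN_{\Theta_1}[\omega]=2\int\psi_y\phi_y+O(\eta).
\]
It remains to construct $\Theta_2$.

\subsection{Separated pairs}
On $\Gamma$, the bracket $\{\Psi,\Xi\}$ is the derivative of $\Xi$ with respect to $\sigma$. The function $p_0$ in \eqref{eq:p0} is smooth and has mean zero. So we can choose $\Theta_2\in C_c^\infty(\HH)$, depending smoothly on the pair, with
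\[
 \{\Psi,\Theta_2\}=-p_0\Big/\int yp_0\dd\sigma\qquad\text{on }\Gamma .
\]
Then $\int_A\partial_x\Theta_2=-\int y\{\Psi,\Theta_2\}\dd\sigma=1$. Since $(1-K)p_0$ is affine in $y$, we have $\Lambda_{\Theta_2}=\alpha+\beta y$ on $\Gamma$ for some constants $\alpha,\beta$. The function $\Lambda_{\Theta_2}$ is bounded and Lipschitz, because $\Gamma$ is smooth. Therefore $|\Lambda_{\Theta_2}-\alpha-\beta y|\le C|\Psi|$ in $\HH$. Now \eqref{eq:N}, \eqref{eq:rellich} and Proposition~\ref{prop:coerc} give $\cN_{\Theta_2}=O(\eta)$, and \eqref{eq:Th2} follows.

\subsection{The Sadovskii dipole}
Here the family moves by dilation, which changes the area. The test function must therefore take different values ahead of the dipole and behind it. We choose
\[
 \Theta_2=\frac{2F(x)-\Theta_1}{3P},\qquad F(x)=\int_0^xf .
\]
It is Lipschitz with respect to dilations of $A$. Since $\int f^2=2P$, we have $\int_A\partial_x\Theta_2=1$.

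For the first part of \eqref{eq:Th2} we need $\int f|w|\le C\sqrt D$. In $\{y\ge f/2\}$ this is Proposition~\ref{prop:coerc}(a). In $\{y<f/2\}$, Lemma~\ref{lem:contact}(a) gives
\begin{equation}\label{eq:low}
 \Psi\ge c\,yf .
\end{equation}
So the masses $m(x)$ of $|w|$ on the vertical slices of that region satisfy $\int fm^2\le CD$, and Cauchy--Schwarz applies.

\subsubsection{The linear term}
We have $\{\Psi,2F-xy\}=X\cdot\nabla\Psi+2(f-y)\Psi_y$, which equals $-\zeta$ on $\Gamma$. By \eqref{eq:dil}, and since $\Psi_y=\Psi/y-y\vartheta$,
\begin{equation}\label{eq:key}
 \Lambda_{2F-xy}=Wy+2\Psi-2(f-y)y\vartheta+2\,\frac{f-y}y\,\Psi .
\end{equation}
The first term contributes $O(\eta)$ to $\int w\Lambda$. The next two contribute $O(D)$, by Lemma~\ref{lem:contact}(a). The last term is at most $2|\Psi|$ in absolute value outside $A$.

Inside $A$ the last term does not vanish on the axis, and its contribution can be of size $\sqrt D$. But it is nonnegative there, while $w\le0$. Together with \eqref{eq:cut}, this gives
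\[
 \int w\Lambda_{\Theta_2}\le C\eta .
\]

\subsubsection{The quadratic term}
By \eqref{eq:rellich},
\begin{equation}\label{eq:quad}
 \int w\{\phi,F\}=\int f'\phi_x\phi_y+\frac12\int f(x)\phi_y(x,0)^2\dd x .
\end{equation}
We show that this is $O(\mu(D))$. We use the following observation: if $h\ge0$, $\int h\le CD$ and $\sup_x\int h\dd y\le C$, then
\begin{equation}\label{eq:log}
 \int_{|x|<l}\lambda h\le C\mu(D).
\end{equation}
To see this, split the integral at $d=D$. The observation applies to $h=|\nabla Gw'|^2$ whenever $|w'|\le|w|$, because $\nabla Gw'$ is bounded in $H^1$. As $|f'|\le C\lambda$, this bounds the first term of \eqref{eq:quad}.

For the second term, let $\Delta=\{|x|<l,\ y<c_0d\}$, with $c_0$ so small that $y<f/2$ in $\Delta$. Write $w=w_1+w_2$ with $w_1=w\one_\Delta$. Put $\phi_i=Gw_i$ and $v_i=\partial_y\phi_i(\cdot,0)$.

The function $\phi_2$ vanishes on the axis and is harmonic in the half-disc $B_x$ of radius $c_1d(x)$ about $(x,0)$. So $v_2(x)^2\le Cd^{-2}\int_{B_x}|\nabla\phi_2|^2$. Since $f\le Cd\lambda$,
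\[
 \int fv_2^2\dd x\le C\int_{|x|<l}\lambda|\nabla\phi_2|^2\le C\mu(D).
\]

Next, $v_1(\cdot)=\int P_y(\cdot-x)w_1(X)\dd X$, where $P_y$ is the Poisson kernel. In $v_1^2$, order the two source points by height. The integral over the lower one is at most the height $y$ of the upper one. Thus
\[
 \int fv_1^2\dd x\le2\int|w_1|\,y\,\mathcal Pf .
\]
Lemma~\ref{lem:contact}(c) gives $f(x')\le C\lambda(x)(d(x)+|x-x'|)$, and $f$ has bounded support. Hence $\mathcal Pf\le Cd\lambda^2\le C\lambda f$ in $\Delta$. By \eqref{eq:low} and \eqref{eq:log},
\[
 \int fv_1^2\dd x\le C\int\lambda|\Psi||w_1|\le C\mu(D).
\]
Since $D\le C\eta$, this proves \eqref{eq:Th2} and Proposition~\ref{prop:virial}.\qed

\section{The collision}\label{sec:collision}
We drop the superscript $\eps$ and put $b=\eps r$. The symbol $o(1)$ denotes quantities tending to zero uniformly for $\tau\le T$.

\subsection{Global bounds}
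Transport of $\omega/r$ gives $0\le\omega\le b$. The circulation $\int\omega=M_1+o(1)$ and the energy $\mathcal E=\frac12\int b|u|^2$ are conserved. The axisymmetric Biot--Savart law satisfies \cite{GS}
\begin{equation}\label{eq:BS}
 |u(X)|\le C\int\frac{\omega(X')}{|X-X'|}\dd X'\le C\|\omega\|_{L^1}^{1/2}\|\omega\|_{L^\infty}^{1/2}.
\end{equation}
Along trajectories $\mathrm db/\mathrm d\tau=u^r$. Hence $b\le C$ on the support of $\omega$ for $\tau\le T$.

The impulse $Z=\int z\omega$ decreases, as observed in \cite{CJ}. Indeed, integration by parts gives $\int\omega u^z=-\frac12\int_{r=0}(u^z)^2\dd z-\int(u^r)^2/r$, so
\begin{equation}\label{eq:Z}
 \frac{\mathrm dZ}{\mathrm d\tau}\le-\int\frac{(u^r)^2}b .
\end{equation}

Write $bu=(\partial_z,-\partial_r)(b^{1/2}\Sigma)$. Then $-\Delta\Sigma+\frac3{4r^2}\Sigma=b^{1/2}\omega$ in the quadrant, with zero boundary values. The maximum principle gives $0\le\Sigma\le G(b^{1/2}\omega)$. By \eqref{eq:EP},
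\begin{equation}\label{eq:En}
 \mathcal E\le E[b^{1/2}\omega]\le C .
\end{equation}

Let $a$ be a radius such that $R=\eps a$ lies in a fixed compact subset of $(0,\infty)$. Use the coordinates $(x,y)=(r-a,z)$, and set
\[
 \tilde\omega=\min\{\omega/R,1\},
\]
extended by zero to $\HH$. Then $\omega\le C\tilde\omega$ everywhere, and $\omega=(R+o(1))\tilde\omega$ for $|x|\le\eps^{-1/2}$. We claim that
\begin{equation}\label{eq:vel}
 u=R\,(\partial_y,-\partial_x)G\tilde\omega+o(1)\qquad\text{uniformly on bounded subsets of }\overline\HH .
\end{equation}
The difference of the two fields, reflected across $y=0$, is bounded. Its divergence $-u^r/r$ and its curl $\omega-R\tilde\omega$ tend to zero locally uniformly. Along any sequence of times and radii it therefore has a locally uniform limit point, which is harmonic. The limit belongs to $L^2(\R^2)$ by \eqref{eq:En} and \eqref{eq:EP}, so it is zero. This proves \eqref{eq:vel}.

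At $t=0$, \eqref{eq:vel}, \eqref{eq:data} and Fatou's lemma give
\begin{equation}\label{eq:E1}
 \mathcal E\ge E_1-o(1).
\end{equation}

\subsection{Propagation along one family}
Let $I$ be a compact interval. In this subsection $(B_R)_{R\in I}$ denotes either $(A_R)$, with $I\subset(R_-,R_c)$, or $(S_R)$, with $I\subset(0,\infty)$. In the second case $I$ may extend below $R_c$. The quantities $W,k,M,P,E,V$ refer to $B_R$.

\begin{proposition}\label{prop:prop}
Let $\hat R$ solve $\hat R'=\hat RW(\hat R)$ on $[\tau_1,\tau_2]\subset[0,T]$, with values in the interior of $I$. Suppose that at times $\tau^\eps\in[\tau_1,\tau_2]$ there are radii $a$ such that
\begin{equation}\label{eq:close}
 \eps a-\hat R=o(1),\qquad\int(y+k)\,\big|\omega(a+x,y)-\hat R\one_{B_{\hat R}}\big|=o(1).
\end{equation}
Then \eqref{eq:close} holds uniformly on $[\tau^\eps,\tau_2]$, for suitable radii $a(t)$.
\end{proposition}
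\begin{proof}
\emph{Modulation.} We determine $a(t)$ by $\int\omega(a+x,y)g(x,y)=0$. Put
\[
 R=\eps a,\qquad w=\tilde\omega-\one_{B_R},\qquad\delta=Z-RP(R),
\]
and define $\phi$ and $D$ as in Section~\ref{sec:coerc}, relative to $B_R$. Since $\int_{B_R}g_x\ge c$, the condition on $a$ can be met at time $\tau^\eps$ by changing $a$ by $o(1)$. At that time $D$ and $\delta$ are $o(1)$. After decreasing $D_0$, the implicit function theorem gives a Lipschitz function $a(t)$ as long as $D\le D_0$ and $R\in I$. We work on this time interval.

\emph{The excess controls the distance.} We check \eqref{eq:H} for $\tilde\omega$. We have $\int gw=o(1)$ and $\int yw\le\delta/R$. If $k>0$, then $\int w\le o(1)$ by \eqref{eq:AR}. For the energy, let $w_\infty=\tilde\omega\one_{|x|>\eps^{-1/2}}$. Then
\[
 b^{1/2}\omega\le(R^{3/2}+o(1))\tilde\omega+Cw_\infty .
\]
Since $P[w_\infty]\le CD$, we have $E[w_\infty]\le CD^{4/3}$. The interaction of $w_\infty$ with $\one_{B_R}$ is $o(1)$, and its interaction with $w$ is $O(D^{1/2+2/3})$. So \eqref{eq:En} and \eqref{eq:E1} give
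\[
 E[\tilde\omega]\ge E_1/R^3-CD^{7/6}-o(1).
\]
Thus \eqref{eq:H} holds with $\eta=C\delta_++CD^{7/6}+o(1)$. If $D_0$ is small, Proposition~\ref{prop:coerc} yields
\begin{equation}\label{eq:Ddelta}
 D+\eta\le C\delta_++o(1).
\end{equation}

\emph{The speed.} Let $\Xi$ be $g$ or the function $\Theta$ of Proposition~\ref{prop:virial}. By \eqref{eq:euler} and \eqref{eq:vel},
\begin{equation}\label{eq:test}
 \frac{\mathrm d}{\mathrm dt}\int\omega\,\Xi(r-a,z)
 =R^2\cN_\Xi[\tilde\omega]-R(\dot a-RW)\int\tilde\omega\,\Xi_x+o(1)(1+|\dot a|).
\end{equation}
Here $\nabla\Xi$ is supported in a vertical strip, and the part $y>L$ of this strip contributes $O((1+|\dot a|)/L)$ because $Z$ is bounded. The dependence of $\Theta$ on $R$ contributes $O(\eps|\dot a|)$.

For $\Xi=g$ the left side vanishes, and $\cN_g=\int w\{\Psi,g\}+\int\tilde\omega\{\phi,g\}=O(\sqrt D)$. Therefore
\begin{equation}\label{eq:speed}
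 \frac{\mathrm dR}{\mathrm d\tau}=\dot a=RW+O(\sqrt D)+o(1).
\end{equation}
For $\Xi=\Theta$, put $J=R^{-1}\int\omega\Theta$, which is bounded. Combining \eqref{eq:test}, \eqref{eq:speed}, \eqref{eq:Thx} and \eqref{eq:virial}, we find
\begin{equation}\label{eq:upper}
 \frac VW(\dot a-RW)+\eps\frac{\mathrm dJ}{\mathrm d\tau}
 =R\,\cN_\Theta[\tilde\omega]+O(D)+o(1)\le2R\int\psi_y\phi_y+C\mu(\eta)+o(1).
\end{equation}

\emph{The evolution of the excess.} Along the family, $E'=WP'+kM'$. Also $RE'=-3E$, and $RM'=-M$ whenever $k>0$. By \eqref{eq:ident},
\begin{equation}\label{eq:slope}
 W\,(RP)'=WP+kM-3E=-E-\tfrac12WP=-V .
\end{equation}
In \eqref{eq:Z}, restrict the integral to a large ball about $(a,0)$, apply \eqref{eq:vel}, and discard $\phi_y^2$. Since $\phi_y$ is bounded in $L^2$, letting the radius of the ball increase gives
\[
 \frac{\mathrm dZ}{\mathrm d\tau}\le-RV-2R\int\psi_y\phi_y+o(1).
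\]
With \eqref{eq:slope}, this becomes
\[
 \frac{\mathrm d\delta}{\mathrm d\tau}\le\frac VW(\dot a-RW)-2R\int\psi_y\phi_y+o(1).
\]
Now insert \eqref{eq:upper}. The terms linear in $\phi$ cancel, and \eqref{eq:Ddelta} gives
\[
 \frac{\mathrm d}{\mathrm d\tau}(\delta+\eps J)\le C\mu(\delta_+)+o(1).
\]

\emph{Conclusion.} Since $\int_0^1\dd s/\mu(s)=\infty$, Osgood's lemma gives $\delta_+=o(1)$. Hence $D=o(1)$, and $R-\hat R=o(1)$ by \eqref{eq:speed}. The conditions $D\le D_0$ and $R\in I$ therefore persist up to $\tau_2$.

By Proposition~\ref{prop:coerc}(a), $\int(y+k)|w|=o(1)$. Finally $\omega/R\ge\tilde\omega$, while $\int(y+k)\omega/R\le P+kM+o(1)$. So $\int(y+k)(\omega/R-\tilde\omega)=o(1)$, and \eqref{eq:close} follows.
\end{proof}

\subsection{Proof of the main theorem}
\emph{Passage through contact.} Apply Proposition~\ref{prop:prop} to $(A_R)$. It gives (ii), with weight $1+z$, and $\eps a\to\sR$ on every interval $[0,\tau']$ with $\tau'<\tau_c$.

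If $T\ge\tau_c$, a diagonal argument gives these conclusions on $[0,\tau^\eps]$ for some $\tau^\eps\uparrow\tau_c$. Let $\hat R$ be given by \eqref{eq:43}, continued slightly to the left of $\tau_c$. Since $A_R\to S_{R_c}$ as $R\uparrow R_c$, condition \eqref{eq:close} holds at time $\tau^\eps$ for the family $(S_R)$. A second application of the proposition proves (ii) and $\eps a\to\sR$ on $[0,T]$. No estimate uniform in $k\downarrow0$ is needed.

\emph{The maximal vorticity.} Write $\omega=\sR\one_{A_\sR}(r-a,z)+\omega'$. Then $\omega'$ is bounded in $L^1\cap L^\infty$, and $\int z|\omega'|=o(1)$. So its mass in balls of any fixed radius tends to zero uniformly. By \eqref{eq:BS},
\begin{equation}\label{eq:far}
 |u(r,z)|\le\frac C{1+|r-a|+z}+o(1).
\end{equation}
For fixed $\theta>0$, a particle with $b\ge\sR(\tau)+\theta$ thus has $\mathrm db/\mathrm d\tau=o(1)$. Since $\sR$ increases, and initially $b\le1+o(1)$, we obtain $\omega\le b\le\sR+o(1)$ on the support. The matching lower bound for $\|\omega\|_{L^\infty}$ follows from (ii). This proves (i).

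\emph{The wake.} By \eqref{eq:far}, $\int|u||\omega'|=o(1)$. Hence \eqref{eq:vel}, \eqref{eq:ident} and \eqref{eq:ode} give
\[
 \frac{\mathrm d}{\mathrm d\tau}\int\varphi(b)\omega=\int\varphi'(b)u^r\omega
 =\varphi'(\sR)\,\sR^2WM+o(1)=\varphi'(\sR)\gamma(\sR)\sR'+o(1).
\]
Integrate in $\tau$, and then by parts in $\sR$. This gives (iii) and completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
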